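\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\T}{\mathbb T}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
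\newcommand{\sT}{\mathsf T}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Correlation length of 4D lattice Yang--Mills]{Divergence of the correlation length in\\ 4D lattice Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the correlation length of Wilson's lattice Yang--Mills theory on $\Z^4$ is at least $\frac1{12}\exp(\beta^{1/500})$ at large inverse coupling $\beta$. This holds for every compact structure group of positive dimension, in particular $\mathrm{SU}(N)$, and for every infinite volume limit along even tori. The mass gap therefore vanishes faster than any power of the coupling. The bound follows from sharp asymptotics for plaquette correlations up to stretched exponential distances, which also give a free Maxwell scaling limit of the pure non-Abelian theory. The proof renormalises the drift of the Langevin dynamic instead of the density of the measure. It combines axial and Landau gauges with reflection positivity, and uses exact gauge covariance to exclude a mass term without computing it.
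\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We show that the correlation length of four-dimensional (4D) lattice Yang--Mills (YM) theory diverges at weak coupling, at least like a stretched exponential. Let $G$ be a closed subgroup of $\mathrm U(N)$ with Lie algebra $\mfg$ and dimension $D\ge1$. A gauge field assigns an element $U(x,y)=U(y,x)^{-1}\in G$ to each oriented bond. Write $U(\partial p)$ for the holonomy around a plaquette $p$, and put
\[
\cE_p=\tfrac\beta2|U(\partial p)-1|^2=\beta\operatorname{Re}\operatorname{Tr}(1-U(\partial p)),
\]
where $|\cdot|$ is the Hilbert--Schmidt norm. Wilson's measure on the torus $(\Z/2n\Z)^4$ has density proportional to $\exp(-\sum_p\cE_p)$ with respect to Haar measure. We call any weak limit point $\mu$ of these measures as $n\to\infty$, with $\beta$ fixed, a \emph{periodic state}.

For a plaquette $p$ in the $(1,2)$-plane, define the correlation length $\xi\in[0,\infty]$ by
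\begin{equation}\label{eq:xi}
\cC(r)=\operatorname{Cov}_\mu(\cE_p,\cE_{p+re_4}),\qquad
\frac1\xi=\liminf_{r\to\infty}\Big(-\frac1r\log|\cC(r)|\Big).
\end{equation}
The mass gap, which is the rate of exponential decay common to all local gauge invariant observables, is at most $1/\xi$.

Particles of finite mass can emerge in a continuum limit only if lattice correlations extend over a diverging number of spacings. For simple $G$, asymptotic freedom predicts that $\log\xi$ is of order $\beta$. Chatterjee's formulation of the mass gap problem \cite[Problem~5.1]{Cha19} accordingly has two parts: show that $\xi<\infty$ for every $\beta$, and show that $\xi\to\infty$ as $\beta\to\infty$.

Our main result, Theorem~\ref{thm:xi}, settles the second part for all periodic states:
\[
\xi\ge\tfrac1{12}\exp(\beta^{1/500})\qquad\text{for all large }\beta .
\]
In fact we determine the leading behaviour of $\cC(r)$ up to this distance. We also treat correlations of $n$ plaquettes (Theorem~\ref{thm:corr}) and deduce that they converge to those of $D$ free Maxwell fields when the lattice spacing $\eps$ tends to zero with $\log(1/\eps)\le\beta^{o(1)}$ (Corollary~\ref{cor:limit}). The infinite volume limit is always taken first.

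\subsection{Difficulties, new ingredients and strategy}

Our argument has points in common with the work of Chevyrev and Shen \cite{CS23} on the 2D YM measure. They identify the limit of a lattice gauge theory through its Langevin dynamic. The errors of the discretisation add up to a mass term which is impractical to compute, and they determine it from the exact gauge covariance of the lattice model. Their a priori bounds, building on \cite{Che19}, turn gauge invariant information at all scales into bounds on the connection by means of axial and Landau gauges. Like them, we determine a mass term from gauge covariance without computing it, and we also use axial and Landau gauges. Regularity structures are unavailable in 4D, and we proceed as follows.

1. We follow the \emph{drift} of a sequence of noisy block fields, that is, the logarithmic derivative of their laws. A renormalisation group for densities has to control large fields everywhere at once, and in infinite volume these occur somewhere almost surely. The drift at one bond makes sense in infinite volume and need only be approximated in $L^1$. Large fields then cost their probability and nothing more (Section~\ref{sec:drift}).

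2. We approximate the drift by its perturbation series up to an order $K$, which may be as large as a small power of $\beta$. The only terms which could grow geometrically with the scale are excluded by symmetry, the essential one being the mass term. Because the coupling is smaller than a large negative power of $K$, a crude count of Feynman graphs handles all other terms (Section~\ref{sec:formal}). Power counting is done in a Landau gauge, and integration in an axial gauge.

3. The drift does not bound the curvature, because a constant curvature solves the linearised equations. Left alone, this mode would grow under each blocking. We control it by reflection positivity, using that the curvature is odd under a reflection. To compare curvatures at different sites we transport them along paths which descend through all scales to the reflection plane (Section~\ref{sec:tails}).

Errors start at $e^{-K}$ and grow by a power of $\beta$ in each step. We can therefore take $\sqrt K$ steps, which explains the form of our bound.

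\subsection{Related works and open problems}

The closest work is Ba{\l}aban's proof of ultraviolet stability in 4D \cite{Bal84,Bal85,Bal87,Bal89}; see also \cite{MRS93}. It covers more scales than we do. However, it concerns effective densities on a finite torus, and its extension to expectations of observables and to infinite volume is among the problems listed in \cite{JW06}. We borrow from it the covariant block average, the use of constrained minimisers, and the use of Ward identities to remove relevant terms. That control in finite volume need not pass to infinite volume was stressed in \cite{PS95}. The combination of integration by parts with a priori bounds from reflection positivity goes back, for spin systems, to \cite{BFLLS81}.

For non-Abelian groups at weak coupling, the leading term of the free energy was found in \cite{Cha16}. Gaussian scaling limits were constructed in \cite{Cha24,RYZ26} in the presence of a Higgs field, which makes the gauge field massive. For $G=\mathrm U(1)$ much more is known: the 4D theory has a massless phase \cite{Gut80,FS82}, and there are Gaussian continuum limits \cite{Gro83,Dri87}. Finiteness of $\xi$ is known at strong coupling \cite{OS78,SZZ23}; see \cite{She26} and \cite{Mis26} for recent results on anisotropic and partly compactified models. For the analogous 2D $O(4)$ spin model, sharp two-sided mass bounds were recently announced in \cite{OAI26}. A full construction of 4D YM theory is claimed in \cite{FaS26}. We have not verified that claim and do not use it, and the later work \cite{BCHZ26} still lists the lattice mass gap as open. Apart from that claim, we know of no proof in the literature that $\xi\to\infty$ for $\mathrm{SU}(N)$, at any rate.

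We do not prove that $\xi$ is finite. The exponent $1/500$ is not optimised, but the predicted exponent $1$ appears to require a finer treatment of large fields. Our scaling limits are free, and the existence of an interacting one remains open. It would also be of interest to treat Gibbs states which are not reflection positive.

\section{Main results and preliminaries}

\subsection{Notation}\label{sec:notation}

On $\mathbb R^4$, $|x|$ is the supremum norm. A bond is written $b=(b_-,b_+)$. When measuring distances we identify bonds and plaquettes with their lowest corner. We write $[x,y]$ for a straight path. We use the usual operators $d,d^*$ on lattice forms, so that $d\lambda(b)=\lambda(b_+)-\lambda(b_-)$. The gradient $\nabla$ acts on components and $\Delta=d^*d+dd^*=\nabla^*\nabla$. For forms, $\|\cdot\|$ is the $\ell^2$ norm. By \cite{Uch98}, the kernel of $\Delta^{-1}$ satisfies
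\begin{equation}\label{eq:green}
\mathsf G(x)=\frac1{4\pi^2\,x\cdot x}+\mathsf G_1(x)+O(|x|^{-6}),
\end{equation}
where $\mathsf G_1$ is smooth away from $0$ and homogeneous of degree $-4$.

Gauge transformations act by $U^u(b)=u(b_-)U(b)u(b_+)^{-1}$. In a box $\Lambda$ with root $x_0$, let $\pi_x$ be the path from $x_0$ to $x$ which adjusts the four coordinates in order. These paths form the \emph{comb tree}, and $u(x)=U(\pi_x)$ is the \emph{axial gauge}. Filling loops with plaquettes gives
\begin{equation}\label{eq:axial}
|U^u(b)-1|\le4\diam(\Lambda)\max_{p\subset\Lambda}|U(\partial p)-1|,\qquad b\subset\Lambda .
\end{equation}
Fix an orthonormal basis $(\se_i)$ of $\mfg$. Let $\Log\colon G\to\mfg$ be the logarithm multiplied by a smooth cutoff in $|U-1|$ which equals one near the identity.

Put $g=\beta^{-1/2}$. We use an integer parameter $K$ and set
\begin{equation}\label{eq:param}
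(\log\beta)^4\le K\le\beta^{1/200},\qquad R=K^2,\quad \rho=K^{10},\quad h=K^{14},\quad \gamma=K^{-50},\quad k_*=\lfloor\sqrt K\rfloor .
\end{equation}
Thus $g\le K^{-100}$. We always assume that $\beta$, and hence $K$, is large. Constants $C,c>0$ never depend on $\beta$, $K$, the state, or the scale.

\subsection{Block fields and their Langevin drifts}\label{sec:block}

A periodic state is invariant under lattice symmetries. It is also reflection positive: if $\theta$ is the reflection in $\{x_\nu=0\}$, then $\mu(f\cdot f\circ\theta)\ge0$ for bounded real $f$ depending on the bonds in $\{x_\nu\ge0\}$. Indeed, the two halves of an even torus are conditionally independent mirror images given the bonds in the two fixed planes.

Let $\sD_bf\in\mfg$ be the gradient of $X\mapsto f(\dots,e^{gX}U(b),\dots)$ at $X=0$. We call a family of bounded $\mfg$-valued functions $\sigma(b)$ the \emph{drift} of a random gauge field if
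\begin{equation}\label{eq:ibp}
\E\,\sD_bf=\E\,f\sigma(b)
\end{equation}
for all smooth cylinder functions $f$. This identity makes the Langevin generator $\sum_b(\sD_b-\sigma(b))\cdot\sD_b$ symmetric. It is a property of the conditional law of $U(b)$ given the other bonds, so $f$ need only be bounded and measurable in those. The drift of $\mu$ is $\sigma_0(b)=\sum_p\sD_b\cE_p$.

Let $M\ge9$ be an odd integer, to be fixed in Section~\ref{sec:linear}. The block with \emph{label} $y\in\Z^4$ is $\sB(y)=\{x:|x-My|<M/2\}$. It carries the comb tree rooted at $My$, and $\sT$ denotes the union of these trees. For a bond $c=(y,y+e)$ and $x\in\sB(y)$, let $\varpi_{c,x}=\pi_x\cdot[x,x+Me]\cdot\pi_{x+Me}^{-1}$ and $\varpi_c=[My,My+Me]$. Put
\[
\bar U(c)=\exp\Big(M^{-4}\sum_{x\in\sB(y)}\Log\big(U(\varpi_{c,x})U(\varpi_c)^{-1}\big)\Big)U(\varpi_c).
\]
Reversing $c$ inverts $\bar U(c)$. The map $U\mapsto\bar U$ is smooth, commutes with coordinate reflections, and sends $U^u$ to $\bar U^{u(M\cdot)}$.

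The \emph{block fields} $U_0,U_1,\dots$ form a Markov chain of gauge fields on $\Z^4$. The law of $U_0$ is $\mu$. Given $U_k=U$, the variables $U_{k+1}(c)=V(c)$ on positively oriented bonds are independent, with densities proportional to $\exp(-\frac\beta2|V(c)-\bar U(c)|^2)$. The normalising constant does not depend on $U$. Let
\[
\cN(U,V)=\tfrac\beta2\sum_c|V(c)-\bar U(c)|^2 .
\]
Then the pair $(U_k,U_{k+1})$ satisfies \eqref{eq:ibp} in the variable $U_k(b)$ with drift $\sigma_k(b)+\sD_b\cN$, and $U_{k+1}$ has drift
\begin{equation}\label{eq:sigma}
\sigma_{k+1}(c)=\E[\sD_c\cN\mid U_{k+1}].
\end{equation}
In particular $|\sigma_k(b)|\le C/g$ for all $k$.

\subsection{Main results}

Let $F$ be the centred Gaussian $\mfg$-valued $2$-form on $\Z^4$ whose $D$ components are independent with covariance $\Pi=d\Delta^{-1}d^*$. This is the lattice Maxwell field. Put
\begin{equation}\label{eq:maxwell}
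\cM(p_1,\dots,p_n)=\E\prod_{i=1}^n\tfrac12\big(|F(p_i)|^2-\E|F(p_i)|^2\big).
\end{equation}
By Wick's formula, $\cM$ is a homogeneous polynomial of degree $n$ in the numbers $\Pi(p_i,p_j)$, $i\ne j$. For example $\cM(p,q)=\frac D2\Pi(p,q)^2$.

\begin{theorem}[Correlation length]\label{thm:xi}
There exist $\beta_0,C$, depending only on $G$, such that for all $\beta\ge\beta_0$ and every periodic state,
\begin{equation}\label{eq:two}
\Big|r^8\,\cC(r)-\frac D{2\pi^4}\Big|\le\frac Cr+\beta^{-1/4}\qquad\text{for all integers }1\le r\le\exp(\beta^{1/500}).
\end{equation}
Moreover $\xi\ge\frac1{12}\exp(\beta^{1/500})$.
\end{theorem}

We deduce this from the following more general estimate.

\begin{theorem}[Plaquette correlations]\label{thm:corr}
Let $n\ge2$ and $\Theta\ge1$. There exist $\beta_0,C$, depending only on $G,n,\Theta$, with the following property. Let $\beta\ge\beta_0$, $1\le r\le\exp(\beta^{1/500})$ and $K=\lceil(\log\beta)^4+(\log r)^2\rceil$. If the mutual distances of $p_1,\dots,p_n$ lie in $[r,\Theta r]$, then every periodic state satisfies
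\[
\Big|\mu\Big(\prod_{i=1}^n\big(\cE_{p_i}-\mu(\cE_{p_i})\big)\Big)-\cM(p_1,\dots,p_n)\Big|\le C\beta^{-1}K^{100+41n}\,r^{-4n}.
\]
\end{theorem}

\begin{corollary}[Scaling limit]\label{cor:limit}
Let $\eps\to0$ and $\beta\to\infty$ with $\log(1/\eps)\le\beta^{o(1)}$. Let $x_1,\dots,x_n\in\mathbb R^4$ be distinct, and let $p_i$ be the plaquette at $\lfloor x_i/\eps\rfloor$ parallel to a fixed coordinate plane $I_i$. Then, for any choice of periodic states,
\[
\eps^{-4n}\mu\Big(\prod_{i=1}^n\big(\cE_{p_i}-\mu(\cE_{p_i})\big)\Big)
\]
converges to the correlation function of the Wick squares $\frac12\,{:}|F_{I_i}(x_i)|^2{:}$ of the $\mfg$-valued free Maxwell field on $\mathbb R^4$.
\end{corollary}

The proofs are given in Section~\ref{sec:corr}. Sections~\ref{sec:linear} and~\ref{sec:formal} are deterministic and construct a candidate for $\sigma_k$. Sections~\ref{sec:drift} and~\ref{sec:tails} show, by induction on $k$, that the candidate is accurate and that the curvature of $U_k$ is small.

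\section{Linear theory and Landau gauge}\label{sec:linear}

Define averages of $0$-forms and $1$-forms by
\[
Q\lambda(y)=M^{-4}\sum_{x\in\sB(y)}\lambda(x),\qquad QA(y,y+e)=M^{-4}\sum_{x\in\sB(y)}A([x,x+Me]),
\]
and put $\ell A(y)=M^{-4}\sum_{x\in\sB(y)}A(\pi_x)$. Then $Qd=dQ$, and the linearisation of $U\mapsto\bar U$ at the identity is $Q-d\ell$. For square summable $1$-forms let
\[
\cI_k(A_0,\dots,A_k)=\|dA_0\|^2+\sum_{j=1}^k\|A_j-QA_{j-1}\|^2 .
\]

\begin{lemma}\label{lem:H}
Exactly one minimiser of $\cI_k$ subject to $A_k=B$ has $d^*A_0$ constant on each block of side $M^k$. Write it as $A_j=H_{j,k}B$, and write the minimum as $\scal{B,\Delta_kB}$. The following hold with absolute constants $C,c$ and $\kappa_0\in(0,1]$.
\begin{enumerate}
\item The operators $\Delta_k$ and $H_{j,k}$ respect translations and coordinate reflections. Moreover $\Delta_kd=0$, $dH_{0,k}d=0$, $H_{i,k}=H_{i,j}H_{j,k}$, and $H_{j,k}$ maps constant forms to constant forms.
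\item $\Delta_k\ge c\,d^*d$ and $|\Delta_k(b,b')|\le Ce^{-\kappa_0|b-b'|}$.
\item For $j<k$ and $l=M^{k-j}$, with $\nabla$ acting on the first argument,
\[
|H_{j,k}(b,b')|\le Cl^{-1}e^{-\kappa_0|b/l-b'|},\qquad |\nabla H_{j,k}(b,b')|\le C\log(M^k)\,l^{-2}e^{-\kappa_0|b/l-b'|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. Let $k\ge1$ and $L=M^k$.

\emph{Step 1: reduction to $A_0$.} The operator $Q^k$ is $Q$ with $M$ replaced by $L$. Schur's test gives
\[
\|Q^kA\|\le L^{-1}\|A\|,\qquad \|dQ^kA\|\le\|dA\|,\qquad \|\nabla Q^kA\|\le\|\nabla A\|.
\]
The operator $\sC_k=\sum_{0\le i<k}Q^iQ^{*i}$ has range one, and $\|\sC_k-1\|\le1/8$. For fixed $A_0=A$, least squares in the increments $A_j-QA_{j-1}$ gives the unique optimum
\begin{equation}\label{eq:Aj}
A_j=Q^jA+\sC_jQ^{*(k-j)}\eta,\qquad \eta=\sC_k^{-1}(B-Q^kA),\qquad \cI_k=\|dA\|^2+\scal{\eta,\sC_k\eta}.
\end{equation}
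In particular $\|dB\|^2\le C\cI_k$.

\emph{Step 2: coercivity.} Let $\sP$ be the orthogonal projection onto functions constant on blocks of side $L$. Add $\|(1-\sP)d^*A\|^2$ to $\cI_k$. The quadratic part in $A$ is then given by
\[
\mathcal A=d^*d+d(1-\sP)d^*+Q^{*k}\sC_k^{-1}Q^k .
\]
We claim that
\begin{equation}\label{eq:coercive}
\scal{A,\mathcal AA}\ge c\,\big(\|\nabla A\|^2+L^{-2}\|A\|^2\big).
\end{equation}
Put $f=d^*A$ and $A'=\Delta^{-1}(d^*dA+d(1-\sP)f)$. Then $A=A'+d\Delta^{-1}\sP f$ and $\|\nabla A'\|\le\|dA\|+\|(1-\sP)f\|$. Hence
\[
d^*Q^kA=d^*Q^kA'+\Delta Q^k\Delta^{-1}\sP f .
\]
The last term is obtained from $Q^kf$ by the Fourier multiplier
\[
\hat\Delta(\zeta)\sum_{\zeta':\,L\zeta'\equiv\zeta}\frac1{\hat\Delta(\zeta')}\prod_{\nu=1}^4\frac{\sin^2(L\zeta'_\nu/2)}{L^2\sin^2(\zeta'_\nu/2)},\qquad \zeta\in[-\pi,\pi]^4 .
\]
All summands are non-negative, and the term $\zeta'=\zeta/L$ alone contributes at least $cL^2$. Thus
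\[
\|\sP f\|=L^2\|Q^kf\|\le C(\|Q^kA\|+\|\nabla A'\|)\le C\scal{A,\mathcal AA}^{1/2}.
\]
Now \eqref{eq:coercive} follows from $\|\nabla A\|^2=\|dA\|^2+\|f\|^2$ and the Poincar\'e inequality $\|A\|\le CL(\|\nabla A\|+\|Q^kA\|)$.

\emph{Step 3: the minimiser.} The penalised functional has the unique minimiser $A=\mathcal A^{-1}Q^{*k}\sC_k^{-1}B$. Test its equation against $d\lambda$ with $\lambda=(1-\sP)d^*A$. Since $Q^k\lambda=0$, this gives $\|d\lambda\|^2=0$, so $\lambda=0$. The equation reduces to $d^*dA=Q^{*k}\eta$, so $A$ also minimises the convex functional $\cI_k$, and $\Delta_kB=\eta$. This proves existence and uniqueness.

The symmetries follow from uniqueness. So does the composition rule, since the blocks are nested. If $B$ is exact then the minimum is zero, whence $\Delta_kd=0$ and $dH_{0,k}d=0$.

\emph{Step 4: kernel bounds.} Conjugate $\mathcal A$ by $e^{\kappa_0\psi}$, where $\psi$ is bounded and $L^{-1}$-Lipschitz. The operators $\sP$ and $Q^k$ have range $O(L)$, and $\sC_k^{-1}$ is given by a Neumann series. The form therefore changes by at most $C\kappa_0(\|\nabla A\|^2+L^{-2}\|A\|^2)$, and \eqref{eq:coercive} survives if $\kappa_0$ is small.

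Take $B=\delta_{b'}$ and let $\psi$ increase to $|\cdot/L-b'|$. On a cube $\square$ of radius $4L$ centred at $Ly$ we obtain
\[
\|\nabla A\|_{\ell^2(\square)}+L^{-1}\|A\|_{\ell^2(\square)}\le Cw,\qquad w=e^{-\kappa_0|y-b'|}.
\]
It follows that $|\eta|\le Cw$ near $y$, which completes (ii). On $\square$ we have $|Q^{*k}\eta|\le CL^{-3}w$. We also have $|f|\le CL^{-2}w$, because $f$ is constant on blocks.

Since $\Delta A=Q^{*k}\eta+df$, the form $A$ is the sum of $\mathsf G*(1_\square Q^{*k}\eta+d(1_\square f))$ and a form which is harmonic inside $\square$. By \eqref{eq:green}, the first summand is $O(L^{-1}w)$ on $\square$, with gradient $O(L^{-2}w\log L)$. The second has $\ell^2(\square)$ norm $O(Lw)$. By interior estimates it is $O(L^{-1}w)$, with gradient $O(L^{-2}w)$, on the middle half of $\square$. Inserting these bounds in \eqref{eq:Aj}, and using $|Q^{*(k-j)}\eta|\le Cl^{-3}w$, proves (iii).

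Finally, $\mathcal A^{-1}$ has an exponentially decaying kernel, so it also inverts $\mathcal A$ on bounded forms. For constant $B$ the solution is $A=B/L$ with $\eta=0$, and $A_j=B/l$.
\end{proof}

By (iii), there is an absolute constant $C_0\ge1$ such that for all $\kappa\le\kappa_0/2$ and $j<k$,
\begin{equation}\label{eq:rows}
\text{the kernel }e^{\kappa(1+|b/l-b'|)}|H_{j,k}(b,b')|\text{ has row sums}\le C_0/l\text{ and column sums}\le C_0l^3 .
\end{equation}
We now \emph{fix an odd $M\ge\max(9,4C_0)$}. Constants may depend on $M$ from here on.

Let $\mathcal Z$ be the space of $1$-forms which vanish on $\sT$. For $Z\in\mathcal Z$ we have $\|Z\|\le C(\|dZ\|+\|QZ\|)$. Indeed, $dZ$ determines $Z$ inside each block. It also determines the differences between the values on the bonds joining two given blocks, and $QZ$ then determines these values. So $\Delta_k+Q^*Q$, compressed to $\mathcal Z$, has a bounded inverse $\Gamma_k$. Conjugating by exponential weights as above, we can \emph{fix $\kappa\in(0,\kappa_0/2]$} such that
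\begin{equation}\label{eq:Gamma}
|\Gamma_k(b,b')|\le Ce^{-2\kappa|b-b'|}\qquad\text{for all }k .
\end{equation}

\begin{lemma}\label{lem:Pi}
Let $\Pi_j=dH_{0,j}\Gamma_jH_{0,j}^*d^*$. Then $\Pi=\sum_{j\ge0}\Pi_j$ and
\[
|\Pi_j(p,q)|\le C(1+j)^2M^{-4j}\exp(-\kappa M^{-j}|p-q|).
\]
\end{lemma}

\begin{proof}
The bound follows from Lemma~\ref{lem:H}(iii) and \eqref{eq:Gamma}. Let $\omega$ be a finitely supported $2$-form. Then $\omega_j=H_{0,j}^*d^*\omega$ is orthogonal to exact forms. Every $A$ can be written as $H_{j,j+1}B+Z+d\lambda$ with $Z\in\mathcal Z$ and $Q\lambda=0$. Hence
\[
\max_A\big\{2\scal{\omega_j,A}-\scal{A,\Delta_jA}-\|B-QA\|^2\big\}
=2\scal{\omega_{j+1},B}-\scal{B,\Delta_{j+1}B}+\scal{\omega,\Pi_j\omega}.
\]
By iteration, $\sum_{j<k}\scal{\omega,\Pi_j\omega}$ is the maximum of $2\scal{\omega,dA_0}-\cI_k$ subject to $A_k=0$. This is at most $\sup_A\{2\scal{\omega,dA}-\|dA\|^2\}=\scal{\omega,\Pi\omega}$. Taking $A_j=Q^jA$ for $j<k$, and using $Q^kA\to0$, gives the opposite inequality in the limit $k\to\infty$.
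\end{proof}

\section{Perturbation series and mass renormalisation}\label{sec:formal}

\subsection{Spaces of series}

We replace $g$ by a formal variable $t$ and write $U=e^{tA}$. A \emph{leg} $\alpha=(b,i)$ labels the coordinate $A_\alpha=\scal{\se_i,A(b)}$ on a positively oriented bond, and is located at $b$. A \emph{series} is $P=\sum_{m,n\ge0}t^mP_{m,n}$, where $P_{m,n}$ is a homogeneous polynomial of degree $n$ with symmetric kernel $P_{m,n}(\alpha_1,\dots,\alpha_n)$. We use two kinds.

An \emph{action} has translation invariant kernels and $1\le n\le m+2$. We put
\[
|P_{m,n}|=\sum_{\alpha_1\text{ at }0}\ \sum_{\alpha_2,\dots,\alpha_n}e^{\kappa\diam\{\alpha_1,\dots,\alpha_n\}}|P_{m,n}(\alpha_1,\dots,\alpha_n)| .
\]
An \emph{observable} is anchored at a finite set $X$ with $\diam X\le K^3$, and has $0\le n\le m+K$. We put
\[
|P_{m,n}|=\sum_{\alpha_1,\dots,\alpha_n}e^{\kappa\max_i\dist(\alpha_i,X)}|P_{m,n}(\alpha_1,\dots,\alpha_n)| .
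\]
In both cases these numbers are required to be finite, and
\[
\|P\|=\sum_{m\le K}\sum_n\gamma^mh^n|P_{m,n}| .
\]
For series in a fine and a coarse field, fine legs are placed at the label of their block. Likewise, when we pass to a coarser lattice, $X$ is replaced by the set of its labels.

The norm is submultiplicative on observables. Write $P(t;A)=\sum_{m\le K}\sum_nt^mP_{m,n}(A)$ for the truncated value of an observable. We will use three elementary facts.
\begin{enumerate}[label=(N\arabic*)]
\item $|P(t;A)|\le\|P\|$ for complex $|t|\le\gamma$ and $\|A\|_\infty\le h$.
\item In this range, changing $A$ only at distance at least $s$ from $X$ changes $P(t;A)$ by at most $2e^{-\kappa s}\|P\|$.
\item A holomorphic function on $|t|\le\gamma$ which is bounded by $1$ and is $O(t^{K+1})$ has modulus at most $(g/\gamma)^{K+1}\le e^{-2K}$ at $t=g$.
\end{enumerate}

Put $A^\lambda(b)=t^{-1}\log(e^{t\lambda(b_-)}e^{tA(b)}e^{-t\lambda(b_+)})$. A scalar series is \emph{invariant} if $P(A^\lambda)=P(A)$ for finitely supported $\lambda$, and $P(\Ad_zA)=P(A)$ for $z\in G$. A $\mfg$-valued observable anchored at a point $x_0$ is called invariant if the first identity holds whenever $\lambda(x_0)=0$, and $P(\Ad_zA)=\Ad_zP(A)$. These are identities between kernels, so we may substitute for $\lambda$ a linear function of the field with exponentially decaying kernel.

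\subsection{The renormalisation map}

We denote the Taylor series in $t$ of $\cE_p$ and $\cN$, with $\beta=t^{-2}$, by the same symbols. Let $J$ be the density of Haar measure in exponential coordinates, normalised by $J(0)=1$. We start from $S_0=\sum_p\cE_p$. Suppose that we have an invariant action
\begin{equation}\label{eq:Sk}
S_k(A)=\tfrac12\scal{A,\Delta_kA}+W_k(A),\qquad W_k=O(t).
\end{equation}
Put
\[
\Sigma(A,B)=S_k(A)+\cN(A,B)-\sum_{b\notin\sT}\log J(tA(b)).
\]
We integrate over the legs outside $\sT$, keeping the \emph{external} fields $\tau=A|_\sT$ and $B$ fixed. Write $\Sigma=\Sigma_0+\cV$ with $\cV=O(t)$, where
\[
\Sigma_0=\tfrac12\scal{A,\Delta_kA}+\tfrac12\|B-QA+d\ell A\|^2 .
\]
Let $\E_0$ be the Gaussian expectation with covariance $\Gamma_k$, centred at the minimiser of $\Sigma_0$. With semicolons denoting joint cumulants and with $q$ copies of $\cV$, define
\begin{equation}\label{eq:cumulant}
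S_{k+1}=\min\Sigma_0-\sum_{q\ge1}\frac{(-1)^q}{q!}\E_0[\cV;\dots;\cV],\qquad
\T_kP=\sum_{q\ge0}\frac{(-1)^q}{q!}\E_0[P;\cV;\dots;\cV].
\end{equation}
Terms of degree zero are dropped from $S_{k+1}$. At each order in $t$ these are finite sums of connected Wick graphs.

\begin{lemma}\label{lem:graphs}
Let $Z$ be centred Gaussian with covariance bounded by $Ce^{-2\kappa|\alpha-\alpha'|}$. Let $\cV(Z,B)=O(t)$ be an action and $P(Z,B)$ an observable. Then the two sums over $q$ in \eqref{eq:cumulant} define an action and an observable. If $\|\cV\|\le C$, then their contributions to \eqref{eq:cumulant} differ in norm from $\cV(0,B)$ and $P(0,B)$ by at most $CK^2h^{-2}$ and $CK^2h^{-2}\|P\|$ respectively.
\end{lemma}

\begin{proof}
Consider a connected graph with $i$ lines. Choose a spanning tree, rooted at $P$ or at the vertex carrying the pinned external leg. Bound the lines outside the tree by $C$, and sum over positions starting from the leaves. The exponent in the weight is at most the sum of the exponents of the vertices and $\kappa$ times the lengths of the tree lines. So the kernel norm of the graph is at most $C^i$ times the product of the kernel norms of its vertices. Each line removes two legs. Since the graph is connected, this preserves the bounds on degrees. It also gains a factor $h^{-2i}$.

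A vertex $\cV_{m,n}$ has $n\le3m$, so a graph of order at most $K$ has at most $4K$ legs before contraction. There are at most $(4K)^{2i}$ ways to choose its lines. The graphs with $i\ge1$ thus have total norm at most $e^{\|\cV\|}\sum_{i\ge1}(CK^2h^{-2})^i$, multiplied by $\|P\|$ in the second case. The graphs with $i=0$ give $\cV(0,B)$ and $P(0,B)$.
\end{proof}

If only the legs in a finite box are integrated, then \eqref{eq:cumulant} gives the formal expansions of $-\log\int e^{-\Sigma}$ and $\int Pe^{-\Sigma}/\int e^{-\Sigma}$. These obey the rules of calculus. One may translate the integration variables and substitute series for the external fields. For an integrated leg $\alpha$ and an external leg $\alpha'$,
\begin{gather}
\T_k(\partial_\alpha P)=\T_k(P\,\partial_\alpha\Sigma),\label{eq:F1}\\
\partial_{\alpha'}S_{k+1}=\T_k\partial_{\alpha'}\Sigma,\qquad
\partial_{\alpha'}\T_kP=\T_k(\partial_{\alpha'}P-P\,\partial_{\alpha'}\Sigma)+\T_kP\cdot\T_k\partial_{\alpha'}\Sigma .\label{eq:F2}
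\end{gather}
The covariance for a box satisfies \eqref{eq:Gamma} uniformly and converges pointwise to $\Gamma_k$. By dominated convergence in each graph, the same rules hold on $\Z^4$.

Our candidate for the drift is the $\mfg$-valued observable $s_k(b)=\sD_bS_k$, anchored at $b_-$. Explicitly, it is defined by
\begin{equation}\label{eq:sk}
\partial_{(b,i)}S_k=\scal{\Psi(t\ad_{A(b)})\se_i,s_k(b)},\qquad \Psi(z)=(e^z-1)/z .
\end{equation}
It is invariant because $S_k$ is.

\begin{lemma}[Gauge covariance]\label{lem:ward}
The action $S_{k+1}$ is independent of $\tau$ and invariant. The same holds for $\T_kP$ if $P(A)$ is an invariant scalar observable. Moreover $s_{k+1}(c)=\T_k(\sD_c\cN)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be finitely supported, and let $\cW$ be the vector field generating $(A,B)\mapsto(A^\lambda,B^{\lambda(M\cdot)})$. It annihilates $S_k+\cN$. Write $\cW=\cW'+\cW''$, where $\cW'$ acts on the integrated legs and $\cW''$ on the external ones. The component of $\cW$ on a bond depends only on the field on that bond and preserves Haar measure. So \eqref{eq:F1} gives $\T_k(\cW'P)=\T_k(P\,\cW'(S_k+\cN))$. Together with \eqref{eq:F2}, this yields first $\cW''S_{k+1}=0$ and then $\cW''\T_kP=\T_k\cW P=0$.

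If $\lambda$ vanishes on $M\Z^4$, then $\cW''$ fixes $B$ and moves $\tau$ by $-d\lambda|_\sT+O(t)$. In each block, such vector fields span all directions in $\tau$ over the ring of series. This proves independence of $\tau$. General $\lambda$ then gives infinitesimal invariance in $B$, which we integrate along $s\lambda$, $s\in[0,1]$. Invariance under $\Ad_G$ is manifest. The last claim is a case of \eqref{eq:F2}.
\end{proof}

The construction has three further symmetries. First, it commutes with coordinate reflections. Second, it commutes with $(t,A,B)\mapsto(-t,-A,-B)$. So all scalar series obtained from the $\cE_p$ by sums, products and \eqref{eq:cumulant} contain only terms with $m+n$ even.

Third, these series have \emph{no terms of degree one}. To see this, let $\vartheta$ be a Chevalley involution of $\mfg$, that is, an automorphism equal to $-1$ on a maximal Abelian subalgebra. As $\vartheta X$ is conjugate to $-X$, it preserves $|X|$, $|e^X-1|$ and $J(X)$. Our series are thus unchanged when $\vartheta$ or $\Ad_z$ acts on all bonds. A linear form on $\mfg$ which is invariant under $\Ad_G$ factors through the centre, where $\vartheta=-1$, so it cannot also be invariant under $\vartheta$ unless it is zero.

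\subsection{Absence of mass and power counting}

Write $P_n=\sum_mt^mP_{m,n}$, regarded as a symmetric multilinear form, and $P^\circ=P-P_0$.

\begin{definition}
An action, or a scalar observable anchored at a point, is \emph{massless} if $P_0=P_1=0$ and $P_2(a,\cdot)=0$ for all constant $1$-forms $a$, and if in addition it is
\begin{itemize}
\item invariant under $x\mapsto-x$, in the case of an action;
\item such that $P_3(a,a,a)=0$ for all constant $a$, in the case of an observable.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:massless}
The actions $S_k$ and the observables $(\T_{k-1}\cdots\T_0\cE_p)^\circ$ are massless.
\end{lemma}

\begin{proof}
Let $P$ be one of these series. It is invariant and $P_1=0$. The generator of $A\mapsto A^\lambda$ is $-d\lambda+t\{\lambda,A\}+O(A^2)$, where $\{\lambda,A\}(b)=\frac12[\lambda(b_-)+\lambda(b_+),A(b)]$. Comparing terms of degrees one and two in $A$ gives
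\[
P_2(d\lambda,A)=0,\qquad 3P_3(d\lambda,A,A)=2tP_2(\{\lambda,A\},A).
\]
By the decay of the kernels, we may take $\lambda$ linear with $d\lambda=a$. For an observable we may also take $A=a$.
\end{proof}

Put $\cL_{j,k}P=P\circ H_{j,k}$. By Lemma~\ref{lem:H}(i), we have $\cL_{j,k}\cL_{i,j}=\cL_{i,k}$, and these maps preserve the vector space of massless series.

\begin{lemma}\label{lem:scaling}
Let $j\le k\le K$ and $l=M^{k-j}$. If $P$ is a massless action, then $\|\cL_{j,k}P\|\le CK^2\|P\|$. If $P$ is a massless observable, then $\|\cL_{j,k}P\|\le CK^2l^{-4}\|P\|$.
\end{lemma}

\begin{proof}
We may assume $j<k$, and we write $H=H_{j,k}$. Without any assumption of masslessness, \eqref{eq:rows} gives for $n\ge1$
\begin{equation}\label{eq:naive}
|(\cL_{j,k}P)_{m,n}|\le(C_0/l)^n|P_{m,n}|\times\begin{cases}4l^4&\text{for actions,}\\1&\text{for observables.}\end{cases}
\end{equation}
For actions we used a column sum for the pinned leg. Since $C_0/l\le1/4$, this suffices for $n\ge4$.

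For $n=2,3$ we need to gain a factor $l^{n-4}$. Given a site $x$, split $H(\cdot,c)$ into the constant form which agrees with it at $x$ and a remainder $H^x(\cdot,c)$. By Lemma~\ref{lem:H}(iii),
\[
\sum_ce^{\kappa|c-x/l|}|H^x(b,c)|\le CKl^{-2}|b-x|\,e^{\kappa|b-x|/l}.
\]
So each remainder gains a factor $CK/l$. The factors depending on $|b-x|$, of which there are at most three, are absorbed by the weight in $|P_{m,n}|$ because $l\ge9$.

For an observable, let $x$ be the anchor. Masslessness forces two remainders if $n=2$, and at least one if $n=3$.

For the cubic part of an action, let $x$ be the position of the first leg, and split the other two. For constant $a,a'$, the number $P_3(\delta_\alpha,a,a')$ does not depend on the position of $\alpha$ and changes sign under $x\mapsto-x$. It is therefore zero, and again there is at least one remainder.

Finally, each component of the quadratic part of an action is a convolution kernel $\mathsf k(z)$ with $\sum_z\mathsf k(z)=0$. Inversion symmetry reads $\mathsf k(z)=\mathsf k(z_0-z)$ for some $z_0$, so also $\sum_zz\,\mathsf k(z)=0$. Thus
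\[
\mathsf k=\sum_z\mathsf k(z)\Big(\delta_z-\delta_0-\sum_\nu z_\nu(\delta_{e_\nu}-\delta_0)\Big).
\]
The bracket is a signed sum of $O(1+|z|^2)$ second differences of point masses within distance $|z|+2$ of the origin. Summation by parts puts one difference on each leg, which gains $CK^2/l^2$.
\end{proof}

\begin{proposition}\label{prop:formal}
For all $k\le K$, the action $S_k$ has the form \eqref{eq:Sk} with $\|W_k\|\le1$. Moreover:
\begin{enumerate}
\item $s_k(b)-\Delta_kA(b)$ is $O(t)$ and has norm at most $C$.
\item For every invariant scalar observable $P$,
\[
\|(\T_kP)^\circ\|\le\tfrac12\|P^\circ\|,\qquad \|(\T_kP)_0-P_0\|\le\|P^\circ\| .
\]
At $t=0$, $\T_kP(B)=\E P(H_{k,k+1}B+Z)$, where $Z$ is centred Gaussian with covariance $\Gamma_k$.
\item $\|(\T_{k-1}\cdots\T_0\cE_p)^\circ\|\le K^{31}M^{-4k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By analyticity, $\|W_0\|\le C\gamma h^3=CK^{-8}$. Suppose that $\|W_j\|\le1$ for $j\le k$, and write $H=H_{k,k+1}$. By Lemma~\ref{lem:ward}, we may compute $S_{k+1}(B)$ with the external fields $\tau=(HB)|_\sT$ and $B^{\ell HB}$. The integration variable is then $A=HB+Z$ with $Z\in\mathcal Z$.

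We have $B^{\ell HB}=B-d\ell HB+O(t)$ and $\ell Z=0$. So the part of $\Sigma$ of order zero becomes
\[
\tfrac12\scal{A,\Delta_kA}+\tfrac12\|B-QA\|^2=\tfrac12\scal{B,\Delta_{k+1}B}+\tfrac12\scal{Z,\Gamma_k^{-1}Z},
\]
where we used that $HB$ minimises the left-hand side. The rest of $\Sigma$ is $\cV=W_k(HB+Z)+\cV'$. Here $\cV'$ comes from $\cN$ and $J$, which are built from fixed local analytic functions of $tA$, $tB$ and $t\ell HB$. Hence $\|\cV'\|\le\sum_{m\ge1}\gamma^m(Ch)^{m+2}\le CK^{-8}$.

In the norm we treat $MZ$, rather than $Z$, as the variable. The substitution $A=HB+Z$ then costs at most $(C_0+e^{2\kappa})/M\le1$ per leg, as in \eqref{eq:naive}. So $\|\cV\|\le C$. Since $K^2h^{-2}=K^{-26}$, Lemma~\ref{lem:graphs} gives \eqref{eq:Sk} at level $k+1$, with
\[
W_{k+1}=\cL_{k,k+1}W_k+q_{k+1},\qquad \|q_{k+1}\|\le CK^{-8}.
\]
We never compute $q_{k+1}$. It is massless, because the other two terms are massless by Lemma~\ref{lem:massless}. Put $q_0=W_0$. For $k<K$, Lemma~\ref{lem:scaling} gives
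\[
\|W_{k+1}\|\le\sum_{j\le k+1}\|\cL_{j,k+1}q_j\|\le CK^{3}K^{-8}\le1 .
\]
This closes the induction, and (i) follows from \eqref{eq:sk}.

The same choice of external fields gives the formula at $t=0$ in (ii), together with
\begin{equation}\label{eq:Tstep}
\|\T_kP^\circ-\cL_{k,k+1}P^\circ\|\le CK^{-26}\|P^\circ\| .
\end{equation}
The bounds in (ii) follow from this and \eqref{eq:naive}, since $\T_k$ fixes constants. For (iii), let $a_k$ be $M^{4k}$ times the norm in question. Summing over scales as for $W_k$, with \eqref{eq:Tstep} and Lemmas~\ref{lem:massless} and~\ref{lem:scaling}, we obtain
\[
a_k\le CK^2\Big(a_0+K^{-26}\sum_{j<k}a_j\Big).
\]
As $a_0\le Ch^2=CK^{28}$, induction gives $a_k\le K^{31}$.
\end{proof}

\section{Identification of the drift}\label{sec:drift}

\subsection{Evaluating series in local gauges}

Let $P$ be an invariant observable anchored at $X$, and fix a root $x_0\in X$. Let $\Lambda(X)$ be the smallest box containing the $R$-neighbourhood of $X$. We call $U$ \emph{regular} on a box if $|U(\partial p)-1|\le gK^2$ for all plaquettes in it.

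If $U$ is regular on $\Lambda(X)$, then by \eqref{eq:axial} its axial gauge is $e^{gA}$ with $|A|\le CK^5$. We extend $A$ by zero and put $P^\sharp(U)=P(g;A)$. If $U$ is not regular on $\Lambda(X)$, we put $P^\sharp(U)=0$. In all cases $|P^\sharp|\le\|P\|$. The choice of gauge hardly matters.

\begin{lemma}\label{lem:chart}
Suppose that $U$ is regular on $\Lambda(X)$, that $\|A'\|_\infty\le\rho$, and that $U^{u'}=e^{gA'}$ on $\Lambda(X)$. Then $|P^\sharp(U)-P(g;A')|\le e^{-K}\|P\|$. For $\mfg$-valued $P$, the same holds with $\Ad_{u'(x_0)}P^\sharp(U)$ in place of $P^\sharp(U)$.
\end{lemma}

\begin{proof}
After a constant gauge transformation we have $u'(x_0)=1$. Let $u$ be the axial gauge. Then $u'u^{-1}$ takes $e^{gA}$ to $e^{gA'}$, so it changes by at most $Cg\rho$ across each bond. Hence $u'u^{-1}=e^{g\lambda}$ with $|\lambda|\le CK^3\rho=CK^{13}$. Extend $\lambda$ by zero.

For $|t|\le\gamma$, the field $A^\lambda$ is holomorphic in $t$ and bounded by $h$. By invariance, $P(t;A^\lambda)-P(t;A)=O(t^{K+1})$. By (N1) and (N3), this difference is at most $2e^{-2K}\|P\|$ at $t=g$. At that value $A^\lambda=A'$ on $\Lambda(X)$, and we conclude by (N2).
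\end{proof}

We say that $\mathbf H_k(\delta)$ holds if, for all plaquettes $p$ and oriented bonds $b$,
\begin{gather}
\P\big(|U_k(\partial p)-1|>gK\big)\le\delta,\label{eq:HA}\\
\E\big|\sigma_k(b)-s_k(b)^\sharp(U_k)\big|\le\delta .\label{eq:HB}
\end{gather}

\begin{theorem}\label{thm:induction}
$\mathbf H_k(e^{-K/2})$ holds for all $k\le k_*$.
\end{theorem}

We prove this at the end of Section~\ref{sec:tails}. The present section provides the first half of the inductive step.

\subsection{One renormalisation step}

Given an anchor set $X$, let $X'$ be the set of its labels, and let $\tilde\Lambda$ be the union of the blocks with labels in $\Lambda(X')$.

\begin{proposition}\label{prop:step}
Suppose that $k<K$, $\delta\ge e^{-K}$ and $\mathbf H_k(\delta)$ holds. Then:
\begin{enumerate}
\item $\P(|U_{k+1}(\partial p)-1|>gK^2)\le\beta^C\delta$ for every $p$.
\item Let $P$ be an invariant scalar observable anchored at $X$. Let $|\phi|\le1$ be a measurable function of $U_{k+1}$ and of the bonds of $U_k$ not contained in $\tilde\Lambda$. Then
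\[
\big|\E\,\phi\,\big(P^\sharp(U_k)-(\T_kP)^\sharp(U_{k+1})\big)\big|\le\beta^C\delta\|P\| .
\]
\item The bound \eqref{eq:HB} holds at level $k+1$ with $\beta^C\delta$ in place of $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $U=U_k$ and $V=U_{k+1}$. The plan is to express $P-\T_kP$ as a divergence and then apply \eqref{eq:ibp}. We prove (ii) and (iii) together. For (iii) we take $X=\{Mc_-\}$ and let $P(A,B)$ be a component of $\sD_c\cN$, whose norm is at most $Ch$.

\emph{Step 1: the good event.} Let $\Omega$ be the event that $|U(\partial p)-1|\le gK$ for all $p\subset\tilde\Lambda$ and $|V(c)-\bar U(c)|\le gK$ for all $c\subset\Lambda(X')$. Each condition of the second kind fails with probability at most $\beta^Ce^{-K^2/2}$. Hence $\P(\Omega^c)\le\beta^C\delta$. On $\Omega$,
\begin{equation}\label{eq:close}
|V(c)-U(\varpi_c)|\le CgK,\qquad c\subset\Lambda(X').
\end{equation}
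So the plaquettes of $V$ in $\Lambda(X')$ are within $CgK$ of the identity. This proves (i).

When $V$ is regular on $\Lambda(X')$, let $V^{u'}=e^{gB}$ be its axial gauge. Define $u$ on $\tilde\Lambda$ by $u(My)=u'(y)$ and $U^u=1$ on $\sT$. Then $u$ depends only on $V$ and $U|_\sT$. On $\Omega$, \eqref{eq:close} shows that $U^u=e^{gA}$ on $\tilde\Lambda$ with $|A|\le CK^5$. We extend $A$ and $B$ by zero.

\emph{Step 2: a formal divergence.} Take $\tau=0$ and write $A=\Gamma_kQ^*B+Z$. Up to a function of $B$,
\[
\Sigma=\tfrac12\scal{Z,\Gamma_k^{-1}Z}+\cV(Z,B).
\]
Let $\|\cdot\|'$ be the norm in the variables $(Z,B)$ with $h$ replaced by $h'=h/K$. The substitution costs a constant factor per leg, so $\|\cV\|'\le C$ and $\|P\|'\le C\|P\|$.

For an observable $O$ which is homogeneous of degree $n\ge1$ in $Z$, put
\[
v[O]=n^{-1}\Gamma_k\,\partial_ZO,\qquad \mathcal RO=\sum_\alpha\big(\partial_\alpha v_\alpha[O]-v_\alpha[O]\,\partial_\alpha\cV\big).
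\]
Let both vanish if $n=0$, and extend linearly. Euler's identity gives
\[
O-\mathcal RO=O|_{Z=0}+\sum_\alpha\big(v_\alpha[O]\,\partial_\alpha\Sigma-\partial_\alpha v_\alpha[O]\big).
\]
The series $\mathcal RO$ consists of graphs with one line. As in Lemma~\ref{lem:graphs},
\[
\|\mathcal RO\|'\le C(K/h')^2\|O\|'\le\tfrac12\|O\|' .
\]
Working modulo $t^{K+1}$, we may therefore take $O=(1-\mathcal R)^{-1}P$ and $v=v[O]$. Applying $\T_k$ and using \eqref{eq:F1} shows that $O|_{Z=0}=\T_kP$. Thus
\begin{equation}\label{eq:stein}
P-\T_kP=\sum_\alpha\big(v_\alpha\,\partial_\alpha\Sigma-\partial_\alpha v_\alpha\big)\mod t^{K+1}.
\end{equation}
If $|t|\le\gamma$ and $|A|,|B|\le\rho$, then $|Z|\le h'$, and we have
\[
\sum_\alpha e^{\kappa\dist(\alpha,X')}\big(|v_\alpha|+|\partial_\alpha v_\alpha|\big)\le C\|P\|,\qquad |\partial_\alpha\Sigma|\le Ch .
\]
By these bounds and (N3), \eqref{eq:stein} holds for the truncated values at $t=g$, up to an error $\beta^Ce^{-K}\|P\|$. At the same cost, we may restrict the sum to the set $I$ of integrated legs within distance $R$ of $X$ on the fine lattice.

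\emph{Step 3: integration by parts.} Let $\chi$ be a product, over the bonds of $\tilde\Lambda$ outside $\sT$, of smooth cutoffs in $U^u(b)=e^{gA(b)}$. We choose them equal to one for $|A(b)|\le\rho/2$ and supported in $|A(b)|\le\rho$. Put $\chi=0$ if $V$ is not regular on $\Lambda(X')$.

Let $\alpha=(b,i)\in I$. Neither $u$ nor $\phi$ depends on $U(b)$. So \eqref{eq:ibp} for the pair $(U,V)$, written in the coordinates $A$, gives
\begin{equation}\label{eq:trueibp}
\E\,\phi\,\big(\chi v_\alpha\hat\Sigma_\alpha-\partial_\alpha(\chi v_\alpha)\big)=0,
\end{equation}
where $v_\alpha=v_\alpha(g;A,B)$ and
\[
\hat\Sigma_\alpha=\big\langle\Psi(g\ad_{A(b)})\se_i,\Ad_{u(b_-)}\big(\sigma_k(b)+\sD_b\cN\big)\big\rangle-\partial_\alpha\log J(gA(b)).
\]
The integrand in \eqref{eq:trueibp} is bounded by $\beta^C\|P\|$, so $\Omega^c$ contributes at most $\beta^C\delta\|P\|$.

On $\Omega$ we have $\chi=1$ and $\partial_\alpha\chi=0$. Moreover $\Lambda(\{b_-\})\subset\tilde\Lambda$. So Lemma~\ref{lem:chart}, \eqref{eq:sk}, the gauge invariance of $\cN$, and (N3) give
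\[
|\hat\Sigma_\alpha-(\partial_\alpha\Sigma)(g;A,B)|\le2|\sigma_k(b)-s_k(b)^\sharp(U)|+\beta^Ce^{-K}\qquad\text{on }\Omega .
\]
Sum \eqref{eq:trueibp} over the at most $\beta^C$ legs in $I$. By \eqref{eq:HB} and Step 2,
\[
\big|\E\,1_\Omega\,\phi\,\big(P(g;A,B)-(\T_kP)(g;B)\big)\big|\le\beta^C\delta\|P\| .
\]

On $\Omega$, $(\T_kP)(g;B)=(\T_kP)^\sharp(V)$ by definition. In case (ii), Lemma~\ref{lem:chart} lets us replace $P(g;A)$ by $P^\sharp(U)$, and we then remove $1_\Omega$. In case (iii) we have $u'(c_-)=1$, so $P(g;A,B)$ is within $\beta^Ce^{-K}$ of the corresponding component of $\sD_c\cN(U,V)$. We use \eqref{eq:sigma} and Lemma~\ref{lem:ward}, and take for $\phi$ the sign of that component of $\sigma_{k+1}(c)-s_{k+1}(c)^\sharp(V)$.
\end{proof}

\section{Tail estimates on the block curvature}\label{sec:tails}

Proposition~\ref{prop:step} has weakened the threshold in \eqref{eq:HA} from $gK$ to $gK^2$. In this section we restore it.

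\begin{proposition}\label{prop:tails}
Let $1\le k\le K$ and $\delta\ge e^{-K}$. Suppose that $\mathbf H_j(\delta)$ holds for $j<k$, that \eqref{eq:HB} holds at level $k$, and that $\P(|U_k(\partial p)-1|>gK^2)\le\delta$ for all $p$. Then $\mathbf H_k(\beta^C\delta)$ holds.
\end{proposition}

We assume these hypotheses in the next two subsections. Let $p$ be a plaquette based at the origin whose first side is $e=e_\nu$. Let $u$ be the axial gauge of $U_k$ in $\Lambda=[-2K^7,2K^7]^4$, rooted at the origin, and put
\[
\Phi(x)=g^{-1}\Ad_{u(x)}\Log U_k(\partial(p+x)).
\]
Let $\Omega$ be the event that $U_k$ is regular on $\Lambda$, so that $\P(\Omega^c)\le\beta^C\delta$. On $\Omega$ we have $U_k^u=e^{gA}$ on $\Lambda$, where
\begin{equation}\label{eq:bigbox}
|A|\le CK^9,\qquad |\Phi(x)-dA(p+x)|\le CgK^{18}\quad\text{for }|x|\le K^7 .
\end{equation}
Let $w$ be the function on $\Z^4$ with Fourier transform $\chi_0(K^6\zeta)$, where $\chi_0$ is a fixed even bump function equal to one near zero. We split $\Phi(0)$ into
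\[
\bar\Phi=\sum_{|x|\le K^7}w(x)\Phi(x)\qquad\text{and}\qquad \Phi(0)-\bar\Phi .
\]

\subsection{Slow modes and reflection positivity}

\begin{lemma}\label{lem:slow}
$\P(|\bar\Phi|>K/4)\le\beta^C\delta$.
\end{lemma}

\begin{proof}
The joint law of $U_0,\dots,U_k$ is invariant under the reflection $\theta$ in $\{x_\nu=0\}$ and under translations of the level $k$ lattice. Let $\mathcal F_+$ be generated by the bonds of $U_0$ in $\{x_\nu\ge0\}$ and the bonds of $U_1,\dots,U_k$ in $\{x_\nu\ge1\}$. A bond of $U_{j+1}$ in $\{x_\nu\ge1\}$ is sampled using only bonds of $U_j$ in $\{x_\nu\ge1\}$. So, given $U_0$, the $\sigma$-algebra $\mathcal F_+$ is independent of its mirror image, and its conditional law depends only on the bonds of $U_0$ in $\{x_\nu\ge0\}$. It follows that reflection positivity extends to $\mathcal F_+$.

The bond $U_k(0,e)$ is not $\mathcal F_+$-measurable. We replace it by a path which climbs through the scales:
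\[
\Xi^+_0=U_0(0,e)\,U_0([e,Me])\,U_1([e,Me])\cdots U_{k-1}([e,Me]).
\]
Applying \eqref{eq:close} at each level $j<k$ shows that
\begin{equation}\label{eq:climb}
|\Xi_0^+-U_k(0,e)|\le CgKk\le CgK^2
\end{equation}
outside an event of probability $\beta^C\delta$. Define $\Xi^-_0$ in the same way with $-e$ in place of $e$. Let $\Xi_i^\pm$ be the translate of $\Xi_0^\pm$ to the level $k$ site $3ie$. Let $b_i=((3i+1)e,(3i+2)e)$, and let $p_i=p+(3i+1)e$ be the plaquette with first side $b_i$.

Let $z_0$ be an independent Haar element of $G$, and define for $i\in\Z$
\[
z_{i+1}=z_i\,\Xi_i^+\,U_k(b_i)\,(\Xi^-_{i+1})^{-1},\qquad
Y_i=g^{-1}\Ad_{z_i\Xi_i^+}\big(\Log U_k(\partial p_i)\big)\,1_{|U_k(\partial p_i)-1|\le gK^2}.
\]
The sequence $(Y_i)$ is stationary and bounded by $2K^2$. For $i\ge0$, $Y_i$ is a function of $z_0$ and $\mathcal F_+$. Under $\theta$, with $z_0$ held fixed and $i'=-1-i$,
\[
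z_i\Xi_i^+\mapsto z_{-i}\Xi^-_{-i}=z_{i'}\Xi^+_{i'}U_k(b_{i'}),\qquad
U_k(\partial p_i)\mapsto U_k(b_{i'})^{-1}U_k(\partial p_{i'})^{-1}U_k(b_{i'}).
\]
Hence $Y_i\mapsto-Y_{-1-i}$, and Lemma~\ref{lem:odd} applies to each component of $Y_i/(2K^2)$. For each $n\le3K^7$ we obtain
\[
\P\Big(\Big|\sum_{i=0}^{n-1}Y_i\Big|>K^{13/2}\Big)\le Ce^{-cK^2}.
\]

Consider now a stretch of the line inside $[-K^7-1,K^7+1]^4$. By \eqref{eq:bigbox} and the translates of \eqref{eq:climb}, we have $|z_0^{-1}z_i\Xi_i^+-u((3i+1)e)|\le CgK^{16}$ along it, outside an event of probability $\beta^C\delta$. The norms of $\sum_iY_i$ and $\sum_i\Phi((3i+1)e)$ then differ by at most $CgK^{25}\le1$. The same argument applies to stretches starting at any other site $x$, after a common rotation by $\Ad_{u(x)}$.

Add the three residue classes modulo $3$ and take a union bound. Outside an event of probability $\beta^C\delta$, the sum of $\Phi$ over every segment parallel to $e$ in $[-K^7,K^7]^4$ is at most $CK^{13/2}$. We have $\sum|\nabla w|\le CK^{-6}$, and $w$ decays rapidly beyond distance $K^6$. Summation by parts along these lines gives $|\bar\Phi|\le CK^{1/2}$.
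\end{proof}

\subsection{Fast modes and the drift}

\begin{lemma}\label{lem:fast}
$\P(|\Phi(0)-\bar\Phi|>K/4)\le\beta^C\delta$.
\end{lemma}

\begin{proof}
Consider the real forms
\[
\omega=\delta_p-\sum_xw(x)\delta_{p+x},\qquad \varphi=(\Delta_k+dd^*)^{-1}d^*\omega .
\]
By Lemma~\ref{lem:H}, the symbol of $\Delta_k+dd^*$ is at least $c|\zeta|^2$ and has uniformly bounded derivatives. It vanishes at zero because $\Delta_kd=0$, and so does its gradient, by positivity. Also $\hat\omega$ vanishes for $|\zeta|\le cK^{-6}$. It follows that, for every $a>0$,
\begin{equation}\label{eq:phi}
\Delta_k\varphi=d^*\omega,\qquad |\scal{\omega,d\varphi}|\le C,\qquad |\varphi(b)|\le C_a(1+K^{-6}|b|)^{-a}.
\end{equation}
In particular $\sum|\varphi|\le CK^{24}$. The parts of $\varphi$ and $\omega$ outside $[-K^7,K^7]^4$ have $\ell^1$ norm $O(K^{-100})$.

Fix $i$, put $Y=\scal{\se_i,\Phi(0)-\bar\Phi}$, and define
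\[
\mathcal X=\sum_b\varphi(b)\scal{\se_i,\Ad_{u(b_-)}\sD_b},\qquad
\sigma(\mathcal X)=\sum_b\varphi(b)\scal{\se_i,\Ad_{u(b_-)}\sigma_k(b)}.
\]
The sums run over one orientation of each bond in $[-K^7,K^7]^4$, with the bonds of the comb tree pointing away from the root. Then $u(b_-)$ does not depend on $U_k(b)$. So \eqref{eq:ibp} gives, for smooth $\psi$,
\begin{equation}\label{eq:Yibp}
\E\,\psi'(Y)\,\mathcal XY=\E\,\psi(Y)\,\sigma(\mathcal X).
\end{equation}
Both $\mathcal XY$ and $\sigma(\mathcal X)$ are bounded by $\beta^C$. We now evaluate them on $\Omega$.

The function $Y$ is unchanged by gauge transformations which are trivial at the root. We may thus compute $\mathcal XY$ at the field $e^{gA}$, where $\mathcal X$ moves $A$ with velocity $\varphi\,\se_i+O(gK^9)$. For any complex field $A'$ with $|A'|\le CK^9$, not necessarily axial, $\Phi(x)-dA'(p+x)$ is holomorphic in $A'$ and $O(gK^{25})$. Cauchy's estimate and \eqref{eq:phi} give $|\mathcal XY|\le|\scal{\omega,d\varphi}|+1\le C$ on $\Omega$.

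By \eqref{eq:HB}, replacing $\sigma_k(b)$ by $s_k(b)^\sharp$ changes $\sigma(\mathcal X)$ by at most $\beta^C\delta$ in $L^1$. Extend $A$ by zero outside $\Lambda$. By Lemma~\ref{lem:chart} and Proposition~\ref{prop:formal}(i),
\[
\Ad_{u(b_-)}s_k(b)^\sharp=\Delta_kA(b)+O(K^{-50})\qquad\text{on }\Omega .
\]
After the replacement, $\sigma(\mathcal X)$ therefore equals $\scal{\omega\,\se_i,dA}+O(K^{-26})$ on $\Omega$. By \eqref{eq:bigbox}, this is within $1$ of $Y$.

For $2\le y\le K$, let $\psi$ increase from $0$ to $1$ on $[y,y+1]$, with $\psi'\le2$. Then \eqref{eq:Yibp} yields
\[
(y-1)\,\P(Y\ge y+1)\le C\,\P(Y\ge y)+\beta^C\delta .
\]
For $y\ge K/(8D)$ we have $C/(y-1)\le e^{-16D}$. Iterating $\lfloor K/(8D)\rfloor$ times gives $\P(Y\ge K/(4D))\le e^{-K}+\beta^C\delta$. The same holds for $-Y$, and for each of the $D$ values of $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tails}]
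On $\Omega$ we have $|U_k(\partial p)-1|\le g|\Phi(0)|$. Apply Lemmas~\ref{lem:slow} and~\ref{lem:fast} and translation invariance.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:induction}}

For $k=0$ we use the chessboard estimate \cite{FILS78}. It applies to a translation invariant measure on an even torus with $\mathsf v$ sites which is reflection positive in all lattice hyperplanes. If $f\ge0$ depends on the bonds of one unit cube, it states that $\E f\le(\E\prod_\square f_\square)^{1/\mathsf v}$, where $f_\square$ is the copy of $f$ carried to the unit cube $\square$ by reflections.

Take $f=e^{\cE_p/4}$. Each plaquette lies in four unit cubes, so $\E\prod f_\square$ is at most the inverse of the partition function. Restricting every bond to distance $g$ from the identity shows that the partition function is at least $(cg^{4D})^{\mathsf v}$. Hence $\mu(e^{\cE_p/4})\le C\beta^{2D}$, and
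\[
\P(|U_0(\partial p)-1|>gK)\le C\beta^{2D}e^{-K^2/8}\le e^{-K}.
\]
The series $s_0(b)$ is the Taylor series of the local function $\sigma_0(b)$. So (N3) gives $\mathbf H_0(\beta^Ce^{-K})$.

By induction, Propositions~\ref{prop:step} and~\ref{prop:tails} give $\mathbf H_k(\beta^{C_1(k+1)}e^{-K})$ for $k\le k_*$, with a fixed constant $C_1$. Finally $(k_*+1)\log\beta\le2K^{3/4}$ by \eqref{eq:param}. \qed

\section{Correlation functions}\label{sec:corr}

\subsection{Proof of Theorem~\ref{thm:corr}}

In this section constants may depend on $n$ and $\Theta$. The value of $K$ in the theorem satisfies \eqref{eq:param}. Let $k\ge0$ be the least integer with $r\le K^{5/2}M^k$, and put
\[
\sa=K^{41}r^{-4}.
\]
Then $k\le\frac12\log r\le\frac12\sqrt K$, so $k_*-k\ge\frac12(\log\beta)^2-1$. Also $K/\log(\beta r)\to\infty$ as $\beta\to\infty$, uniformly in $r$. Hence, for large $\beta$,
\begin{equation}\label{eq:small}
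2^{k-k_*}\le\beta^{-1},\qquad e^{-K/3}\le\beta^{-1}\min(1,\sa^n).
\end{equation}
We renormalise the $n$ plaquettes separately up to scale $k$, and then renormalise their product up to scale $k_*$.

\emph{Step 1: separate flows.} Let $O_{i,j}=\T_{j-1}\cdots\T_0\cE_{p_i}$ and $\bar O_i=O_{i,k}-(O_{i,k_*})_0$. Proposition~\ref{prop:formal} gives
\[
\|O_{i,j}\|\le3K^{31},\qquad \|O^\circ_{i,j}\|\le2^{k-j}\sa\quad(k\le j\le k_*),\qquad \|\bar O_i\|\le3\sa .
\]
By (N3), $\cE_{p_i}$ is within $\beta^Ce^{-K}$ of $O_{i,0}^\sharp(U_0)$ whenever $U_0$ is regular near $p_i$. Apply Theorem~\ref{thm:induction} and Proposition~\ref{prop:step}(ii), with $\phi=1$, at the levels $j<k_*$. This gives
\begin{equation}\label{eq:mean}
|\mu(\cE_{p_i})-O_{i,k_*}(g;0)|\le\|O^\circ_{i,k_*}\|+e^{-K/3}\le2\sa/\beta .
\end{equation}

At each level $j<k$, the anchors are at mutual distance at least $K^{5/2}-1$. The boxes $\tilde\Lambda$ around them have radius at most $CK^2$, so they are disjoint. We may thus apply Proposition~\ref{prop:step}(ii) to one factor at a time, with $\phi$ a multiple of the product of the other factors. Using also \eqref{eq:small} and \eqref{eq:mean}, we obtain
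\begin{align*}
\mu\Big(\prod_i\big(\cE_{p_i}-\mu(\cE_{p_i})\big)\Big)
&=\E\prod_i\big(O_{i,k}-\mu(\cE_{p_i})\big)^\sharp(U_k)+O(e^{-K/3})\\
&=\E\prod_i\bar O_i^\sharp(U_k)+O(\sa^n/\beta).
\end{align*}

\emph{Step 2: the joint flow.} At level $k$, the set of the $n$ anchors has diameter at most $\Theta K^{5/2}+1\le K^3$. So $P=\prod_i\bar O_i$ is an invariant observable anchored at this set, and $\|P\|\le C\sa^n$. By Lemma~\ref{lem:chart}, (N3) and Theorem~\ref{thm:induction}, we may replace $\prod_i\bar O_i^\sharp$ by $P^\sharp$ at a cost $O(\sa^n/\beta)$.

Let $P'=\T_{k_*-1}\cdots\T_kP$. By Proposition~\ref{prop:formal}(ii), $\|P'\|\le C\sa^n$ and $\|(P')^\circ\|\le C\sa^n/\beta$. As in \eqref{eq:mean},
\[
\E P^\sharp(U_k)=P'(g;0)+O(\sa^n/\beta).
\]
The polynomial $P'(t;0)$ is even in $t$. Therefore
\[
|P'(g;0)-P'(0;0)|\le(g/\gamma)^2\|P'\|\le C\beta^{-1}K^{100}\sa^n .
\]

\emph{Step 3: the Gaussian term.} By Proposition~\ref{prop:formal}(ii), at $t=0$ the observable $O_{i,k}(B)$ equals $\frac12|dH_{0,k}B(p_i)|^2$ plus a constant. The remaining steps, followed by evaluation at zero, integrate $B$ against the centred Gaussian law with covariance $\sum_{k\le j<k_*}H_{k,j}\Gamma_jH_{k,j}^*$. Under this law each $\bar O_i$ has mean zero. Thus $P'(0;0)$ is given by \eqref{eq:maxwell} with $\Pi$ replaced by $\sum_{k\le j<k_*}\Pi_j$.

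For $i\ne i'$, Lemma~\ref{lem:Pi} gives
\[
\sum_{k\le j<k_*}|\Pi_j(p_i,p_{i'})|\le\sa,\qquad \sum_{j<k\text{ or }j\ge k_*}|\Pi_j(p_i,p_{i'})|\le\sa/\beta .
\]
For $j<k$ we used that $M^{-j}r>K^{5/2}$. Hence $P'(0;0)=\cM(p_1,\dots,p_n)+O(\sa^n/\beta)$, which completes the proof. \qed

\subsection{Proofs of Theorem~\ref{thm:xi} and Corollary~\ref{cor:limit}}

\begin{proof}[Proof of Theorem~\ref{thm:xi}]
The number $\Pi(p,p+re_4)$ is minus the sum of the second differences of $\mathsf G$ at $re_4$ in directions $1$ and $2$. By \eqref{eq:green}, it equals $\pi^{-2}r^{-4}+O(r^{-5})$. Apply Theorem~\ref{thm:corr} with $n=2$ and $\Theta=1$. Since $K\le2\beta^{1/250}$, we have $C\beta^{-1}K^{182}\le\beta^{-1/4}$ for large $\beta$. This proves \eqref{eq:two}.

Reflection positivity and the Cauchy--Schwarz inequality give
\[
\cC(2r)\ge0,\qquad \cC(2r)^2\le\cC(2r-2)\,\cC(2r+2)\qquad(r\ge1).
\]
Let $s=\lfloor\frac14\exp(\beta^{1/500})\rfloor$. By \eqref{eq:two}, $\cC(2s)>0$ and $\cC(2s)/\cC(4s)=2^8+o(1)$ as $\beta\to\infty$. So all $\cC(2r)$ are positive and $r\mapsto\log\cC(2r)$ is convex. Its slope at infinity is at least its average slope on $[s,2s]$. Consequently
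\[
\frac1\xi\le\frac1{2s}\log\frac{\cC(2s)}{\cC(4s)}=(16\log2+o(1))\exp(-\beta^{1/500}),
\]
and $16\log2<12$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
Apply Theorem~\ref{thm:corr} with $r$ a fixed multiple of $1/\eps$. Then $K=\beta^{o(1)}$, so the error is $o(\eps^{4n})$. By \eqref{eq:green}, for $i\ne j$, $\eps^{-4}\Pi(p_i,p_j)$ converges to the corresponding entry of the kernel of $d\Delta^{-1}d^*$ on $\mathbb R^4$. The claim follows from Wick's formula.
\end{proof}

\appendix

\section{Gaussian tails for sequences which are odd under reflection}

The following lemma plays the role, for reflection positive sequences, of the forward-backward martingale estimate for reversible Markov processes \cite{LZ88}.

\begin{lemma}\label{lem:odd}
Let $(Y_i)_{i\in\Z}$ be a stationary sequence in $[-1,1]$ with the same law as $(-Y_{-1-i})_{i\in\Z}$. Suppose that the bilinear form
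\[
(F,F')=\E\,F(-Y_{-1},-Y_{-2},\dots)\,F'(Y_0,Y_1,\dots)
\]
is positive semi-definite on bounded real measurable functions. Then, for absolute constants $C,c>0$ and all $n\ge1$, $a>0$,
\[
\P\big(|Y_0+\dots+Y_{n-1}|>a\sqrt n\big)\le Ce^{-ca^2}.
\]
\end{lemma}

\begin{proof}
The form is symmetric. Write $\|\cdot\|$ for its seminorm. For bounded $f\colon[-1,1]\to\mathbb R$, put $T_fF(y_0,y_1,\dots)=f(y_0)F(y_1,y_2,\dots)$. By stationarity, the adjoint of $T_f$ is $T_f^*=T_{f(-\cdot)}$. Repeated use of the Cauchy--Schwarz inequality gives
\[
\|T_fF\|^2\le\|F\|^{2-2^{1-j}}\big(F,(T_f^*T_f)^{2^j}F\big)^{2^{-j}}\le\|F\|^{2-2^{1-j}}\|f\|_\infty^2\|F\|_\infty^{2^{1-j}} .
\]
Letting $j\to\infty$ shows that $\|T_f\|\le\|f\|_\infty$.

Let $T$, $T'$ and $T_{(s)}$ correspond to the functions $1$, $y$ and $e^{sy}$. Then $T$ is symmetric, $T'$ is skew, and for $|s|\le1$
\[
T_{(s)}^2=T^2+sS+O(s^2),\qquad S=TT'+T'T .
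\]
The operator $S$ is skew and $\|S\|\le2$. Since $(F,SF)=0$ and $0\le T^2\le1$,
\begin{align*}
\|(T^2+sS)F\|^2&=\|T^2F\|^2-2s\big((1-T^2)F,SF\big)+s^2\|SF\|^2\\
&\le\|T^2F\|^2+\|(1-T^2)F\|^2+2s^2\|SF\|^2\le(1+8s^2)\|F\|^2 .
\end{align*}
Thus $\|T_{(s)}^2\|\le e^{Cs^2}$, and
\[
\E\,e^{s(Y_0+\dots+Y_{n-1})}=(1,T_{(s)}^n1)\le e^{1+Cns^2},\qquad |s|\le1 .
\]
For $a\le\sqrt n$, the claim follows from Markov's inequality with $s=\pm ca/\sqrt n$. For $a>\sqrt n$ the event is empty.
\end{proof}

\end{document}
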